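# High-dimensional g-computation: the minimax rate for dynamic treatment effects under sparse covariate dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** High-dimensional inference for dynamic treatment effects has relied on models for the propensity scores or for the nested outcome regressions. The classical alternative is the parametric g-formula, which models each time-varying covariate given its past. It has been set aside in high dimensions because the errors of so many models accumulate. We determine how fast they must accumulate. Suppose that each covariate leading to the outcome follows a generalized linear model with $s_j$ unknown predictors among $p$ candidates, and that treatment assignment is arbitrary subject to overlap. For a fixed number of stages, the minimax rate from $N$ trajectories is
$$N^{-1/2}+\Big(\sum\nolimits_j s_j^2\Big)^{1/2}\,\frac{\log p}{N}.$$
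The sparsities therefore add in quadrature, however nonlinear the nested regressions are. Up to logarithms, root-$N$ inference tolerates $N$ relevant covariates of bounded in-degree. Consistent estimation tolerates $N^2$, far more parameters than trajectories. Our estimator adapts to the unknown graph and sparsities, and in the root-$N$ regime it is efficient given propensity estimates that are consistent at any rate. The main tool is a new bound on the Rademacher complexity of a composition of stochastic kernels.

## 1 Introduction

Longitudinal studies record many variables at every visit. These variables respond to earlier treatments, guide later ones, and affect one another. A subject-matter expert can often describe how one measurement depends on those before it. It is much harder to describe how physicians choose treatments, or how a distant outcome depends on today's record once all intermediate measurements are averaged out. This paper asks what can be learned about a treatment effect from knowledge of the first kind alone.

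We observe $N$ independent copies of $(S_1,A_1,\dots,S_T,A_T,S_{T+1})$, where the $S_t$ are covariate vectors and $A_t\in\{0,1\}$. Bars denote histories. The outcome is $Y=y(\bar S_{T+1})$ for a known function $y$ with values in $[0,1]$, such as one final measurement or a composite score. For treatment paths $a$ and $a'$, the dynamic treatment effect (DTE) is
$$\theta_a-\theta_{a'},\qquad \theta_a:=E[Y(a)].$$
The two terms are estimated separately, so we fix $a$ and write $\theta=\theta_a$.

### 1.1 Covariate models and their effective sparsity

Put $I_t:=\mathbf 1\{\bar A_t=\bar a_t\}$, $I_0:=1$, and $\pi_t:=P(A_t=a_t\mid\bar S_t,I_{t-1}=1)$.

**Assumption 1.** (a) (Sequential ignorability) $Y(a)\perp A_t\mid \bar S_t,I_{t-1}=1$ for every $t$. (b) (Consistency) $Y=Y(\bar A_T)$. (c) (Overlap) $c_0\le\pi_t\le1-c_0$ for a known $c_0\in(0,1/2)$.

The g-formula of Robins (1986) then gives $\theta=E[\mu_1]$, where
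$$\mu_{T+1}:=Y,\qquad \mu_t(\bar S_t):=E[\mu_{t+1}\mid \bar S_t,I_t=1].\tag{1.1}$$

Bradic, Ji and Zhang (2024), the starting point of this work, obtain root-$N$ inference for $T=2$. They take the $\mu_t$ sparse linear and the $\pi_t$ sparse logistic, with one product-sparsity condition per stage. They also point out that a linear $\mu_1$ is implausible when later covariates are discrete. Zhang, Ji and Bradic (2021) allow one misspecified model per stage, but keep sparse linear and logistic working models. Chernozhukov et al. (2022) allow general learners, provided that both the nested regressions and the inverse weights are learned fast enough. Viviano and Bradic (2021) need no propensity model, but require linear nested regressions. They motivate this by the large estimation error expected from modeling every covariate.

Modeling every covariate is nevertheless the established practice known as the parametric g-formula (Taubman et al., 2009), and plug-in versions continue to be developed (Li et al., 2026). Its component models are compatible by construction, and each concerns an observed variable. To our knowledge, its optimal accuracy in high dimensions was unknown.

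List the coordinates of $S_2,\dots,S_{T+1}$ in time order as $X_1,\dots,X_m$, with values in $[-1,1]$. Let $t(j)$ be the last treatment time before $X_j$, and let $H_j:=(S_1,X_1,\dots,X_{j-1})$. The analyst chooses features $U_j=U_j(H_j)\in[-1,1]^{p_j}$ and a probability measure $\nu_j$ on $[-1,1]$ with cumulant function $\phi_j$. The working model is
$$P(X_j\in dx\mid H_j,I_{t(j)}=1)=\exp\{x\,\beta_j^\top U_j-\phi_j(\beta_j^\top U_j)\}\,\nu_j(dx).\tag{1.2}$$
Logistic regression is the leading example. Put $p:=\max(m,p_1,\dots,p_m,2)$ and $L:=\log(pN)$.

**Assumption 2.** There is an unknown set $J\subseteq\{1,\dots,m\}$ such that $y$ depends on $X_1,\dots,X_m$ only through $X_J$, and the following hold for every $j\in J$.

(a) Model (1.2) is correct, and $\|\beta_j\|_0\le s_j$ for an integer $s_j\ge1$.

(b) The predictor $\beta_j^\top U_j$ depends on $X_1,\dots,X_{j-1}$ only through coordinates in $J$.

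(c) $\lambda_{\min}\big(E[I_{t(j)}\,\phi_j''(\beta_j^\top U_j)\,U_jU_j^\top]\big)\ge\kappa>0$.

The smallest such $J$ consists of the post-baseline variables that enter $Y$ and their post-baseline ancestors. Models outside $J$ may be wrong. There is no model for $S_1$ or for the treatments, and no lower bound on the nonzero coefficients. Define the *effective sparsity*
$$s_*:=\Big(\sum_{j\in J}s_j^2\Big)^{1/2}.$$

**Theorem 1 (Rate of estimation).** There are absolute constants $c,C>0$ with the following property. Let Assumptions 1 and 2 hold, with $\max_{j\in J}s_j\le c\kappa\sqrt{N/L}$. Then the estimator of Section 2.2, which uses none of $J$, $s_j$ and $\kappa$, satisfies
$$E|\hat\theta-\theta|\le C\,c_0^{-T}\Big(\frac1{\sqrt N}+\frac{s_*L}{\kappa N}\Big).\tag{1.3}$$

Theorem 3 gives a matching lower bound for every sparsity profile, when there are sufficiently many candidate predictors. For one equation, (1.3) is the familiar rate of static problems (Cai and Guo, 2017; Athey, Imbens and Wager, 2018; Liu, Wang and Wang, 2023). What is new is the way many equations combine.

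The model has $\sum_js_j$ nonzero parameters. The usual first-order and second-order calculations therefore suggest errors of order $(\sum_js_jL/N)^{1/2}$ and $\sum_js_jL/N$. Likewise, guarantees obtained by learning the whole interventional distribution use a sample size at least linear in the number of variables (Bhattacharyya et al., 2020). Table 1 shows the difference.

**Table 1.** Number of relevant covariates allowed when the $s_j$ are bounded, ignoring logarithms.

| Error bound | Root-$N$ rate | Consistency |
|---|---|---|
| First order, $(\sum_js_j/N)^{1/2}$ | bounded | $o(N)$ |
| Second order, $\sum_js_j/N$ | $O(\sqrt N)$ | $o(N)$ |
| Minimax, $s_*/N$ | $O(N)$ | $o(N^2)$ |

In a linear system, a Euclidean norm can be anticipated from the Cauchy–Schwarz inequality. Here $\mu_t$ is the mean output of an arbitrary nonlinear network. Moreover, when $\sum_js_j\gg N$, the fitted and true trajectory laws can be nearly singular, so that no expansion of one around the other is available. We use an information-theoretic argument instead.

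### 1.2 Organization of the paper

Section 2 defines the estimators. Section 3 gives confidence intervals, the lower bound, and a result for general covariate models. Section 4 contains the complexity inequality behind the upper bounds, Section 5 treats computation, and Section 6 is a discussion. All proofs are in the Supplementary Materials.

### 1.3 Notation

We take $N=2n\ge4$ and split the sample into a training half and an evaluation half. The average over the evaluation half is $\mathbb P_n$, and $\|f\|_n^2:=\mathbb P_nf^2$. We write $\|f\|_{(t)}^2:=E[I_{t-1}f(\bar S_t)^2]$, with the training half held fixed. Mutual information is $\mathsf I(\cdot\,;\cdot)$. Constants $c,C$ are absolute unless stated otherwise.

## 2 The balanced g-computation estimators

### 2.1 The general estimator

Let $q_j(dx\mid h)$, $j\le m$, be any estimates of the conditional laws on the left of (1.2), computed from the training half. We describe the ways in which they might be wrong by a *dictionary*, which is a countable collection of atoms $z$. Each atom belongs to one index $j$. It carries a function $u_z(x,h)$, an amplitude $b_z\in(0,1/2]$, and a code length $\ell_z\ge\log N$, such that
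$$\int u_z(x,h)\,q_j(dx\mid h)=0,\qquad |u_z|\le b_z,\qquad \sum_ze^{-\ell_z}\le1 .\tag{2.1}$$

A *perturbation* is a family of weights $\lambda_z\ge0$ whose sum over the atoms of each index is at most one. Its kernels and its *cost* are
$$q_j^\lambda:=\Big(1+\sum_{z\text{ of index }j}\lambda_zu_z\Big)q_j,\qquad \mathcal C(\lambda):=\sum_z\lambda_zb_z^2\ell_z .$$
Let $Q_{t,\lambda}(\bar s_t)$ be the mean of $Y$ when the history $\bar s_t$ is continued using the kernels $q_j^\lambda$. Thus $\hat\mu_t:=Q_{t,0}$ is the ordinary g-computation estimate of $\mu_t$. Put $\hat\mu_{T+1}:=Y$.

**Algorithm 1 (Balanced g-computation).**

1. From the training half, compute the $q_j$, a dictionary, and arbitrary functions $\hat\pi_t$ with values in $[c_0,1]$. The choice $\hat\pi_t\equiv1/2$ is allowed.

2. On the evaluation half, set $w_0\equiv1$. For $t=1,\dots,T$, let $\mathcal W_t$ be the set of $w\in\mathbb R^n$ with $0\le w_i\le c_0^{-t}I_{ti}$ and
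$$\big|\mathbb P_n[(w-w_{t-1})(Q_{t,\lambda}-\hat\mu_t)]\big|\le\frac{10\,c_0^{-t}}{\sqrt n}\Big\{\sqrt{\mathcal C(\lambda)}+\frac1N\Big\}\quad\text{for all }\lambda.\tag{2.2}$$
Let $w_t$ be the Euclidean projection of $\tilde w_t:=w_{t-1}\mathbf 1\{A_t=a_t\}/\hat\pi_t$ onto the closed convex set $\mathcal W_t$. If that set is empty, put $w_t=\tilde w_t$.

3. Put $\hat\psi:=\hat\mu_1+\sum_{t=1}^Tw_t(\hat\mu_{t+1}-\hat\mu_t)$ and $\hat\theta^{(1)}:=\mathbb P_n\hat\psi$.

4. Exchange the halves to obtain $\hat\theta^{(2)}$. Return $\hat\theta:=(\hat\theta^{(1)}+\hat\theta^{(2)})/2$.

It is enough to impose (2.2) for finitely supported rational $\lambda$, so no measurability issue arises.

Residual balancing is due to Athey, Imbens and Wager (2018), with general function classes treated by Hirshberg and Wager (2021). The recursion in which $w_t$ is balanced against $w_{t-1}$ is that of Viviano and Bradic (2021). Our contribution is the class in (2.2), and the proof that so large a class can be balanced so tightly.

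### 2.2 The Lasso version

Fit each model (1.2) on the training half by minimizing
$$\frac1n\sum_i I_{t(j),i}\{\phi_j(\beta^\top U_{ji})-X_{ji}\,\beta^\top U_{ji}\}+\tau\|\beta\|_1,\qquad \tau:=12\sqrt{L/n}.$$
Call a minimizer $\hat\beta_j$, with $\hat\beta_j=0$ if none exists, and let $q_j$ be the fitted kernel.

Changing the linear predictor by $v$ multiplies $q_j$ by
$$\frac{e^{xv}}{\int e^{x'v}q_j(dx'\mid h)}=1+\sum_{k\ge1}g_{jk}(x,h)\,v^k .\tag{2.3}$$
For complex $|v|\le1/2$, the left side is analytic and bounded by $e^{1/2}/(2-e^{1/2})<5$. Cauchy's estimate gives $|g_{jk}|\le10^k$. Integrating (2.3) shows that each $g_{jk}$ is centered under $q_j$. For $\zeta=(j;l_1,\dots,l_k)$, said to have degree $k$, define
$$\bar u_\zeta:=10^{-k}g_{jk}\,U_{jl_1}\cdots U_{jl_k}.\tag{2.4}$$

The dictionary consists of the functions $\pm2^{-i}\bar u_\zeta$ for $1\le i\le N$, with amplitude $2^{-i}$ and code length $4kL$. There are at most $2Np^{k+1}$ atoms of degree $k$, so (2.1) holds. Algorithm 1 with these choices is the *balanced g-computation Lasso* (BGL).

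## 3 Asymptotic properties

### 3.1 Inference with the BGL estimator

Let $W_t:=I_t/(\pi_1\cdots\pi_t)$ and
$$\psi:=\mu_1+\sum_{t=1}^TW_t(\mu_{t+1}-\mu_t),\qquad\sigma^2:=\operatorname{Var}(\psi).$$
Then $\sigma^2$ is the nonparametric efficiency bound (Bang and Robins, 2005).

**Theorem 2 (Confidence intervals and efficiency).** Fix $T,c_0,\kappa$. Consider any sequence of laws satisfying Assumptions 1 and 2 with $s_*L=o(\sqrt N)$.

(a) For arbitrary $\hat\pi_t$ and fixed $\alpha\in(0,1)$, the interval
$$\hat\theta^{(1)}\pm\sqrt{\frac{\log\{2(T+1)/\alpha\}}n}\;\sum_{t=0}^T\|w_t\|_n$$
has length $O(N^{-1/2})$ and covers $\theta$ with probability at least $1-\alpha-o(1)$.

(b) If $\|\hat\pi_t-\pi_t\|_{(t)}=o_p(1)$ for every $t$, then
$$\sqrt N(\hat\theta-\theta)=N^{-1/2}\sum_{i=1}^N(\psi_i-\theta)+o_p(1).$$
If also $\liminf\sigma>0$, then $\sqrt N(\hat\theta-\theta)/\hat\sigma\leadsto N(0,1)$, where $\hat\sigma^2$ is the sample variance of the $\hat\psi_i$ over both halves.

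Subtracting the expansions for $a$ and $a'$ gives efficient inference on the DTE.

**Remark 1 (Comparison with product-sparsity conditions).** Bradic, Ji and Zhang (2024) require $s_{\mu,t}s_{\pi,t}\log^2p=o(N)$ at each stage, where $s_{\mu,t}$ and $s_{\pi,t}$ are the sparsities of a linear $\mu_t$ and a logistic $\pi_t$. Theorem 2 needs neither model, and part (b) needs no rate for $\hat\pi_t$. In exchange, it models the conditional laws of the covariates in $J$. Neither set of assumptions contains the other.

### 3.2 Minimax optimality

Consider the *binary Markov design*. Here $S_t\in\{-1,1\}^d$ for every $t$, $U_j=S_{t(j)}$, and $\nu_j$ is uniform on $\{-1,1\}$. Model (1.2) says that $X_j$ has conditional mean $\tanh(\beta_j^\top S_{t(j)})$. For a class $\mathcal P$ of laws, write
$$\mathfrak M(\mathcal P):=\inf_{\tilde\theta}\sup_{P\in\mathcal P}E_P|\tilde\theta-\theta(P)|.$$

**Theorem 3 (Lower bounds).** There are an absolute constant $d_0$ and constants $c_T,\kappa_T>0$, depending only on $T$, such that the following hold in the binary Markov design when $d\ge d_0$, $c_0\le1/3$ and $\kappa\le\kappa_T$.

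(a) Let $s_1,\dots,s_{m_0}$ be any positive integers with $\sum_js_j\le d^{1/3}$ and $\max_js_j^2\log d\le N$. There is an outcome function $y$ for which the class $\mathcal P$ defined by Assumptions 1 and 2, with $J=\{1,\dots,m_0\}$ and these $s_j$, satisfies
$$\mathfrak M(\mathcal P)\ge c_T\min\Big\{1,\ \frac1{\sqrt N}+\frac{s_*\log d}N\Big\}.$$

(b) Let $Y=(1+S_{T+1,1})/2$. Let $\mathcal P$ consist of the laws satisfying Assumptions 1 and 2 for some $J$, with every $s_j=s$. If $s^T\le d^{1/3}$ and $s^2\log d\le N$, then
$$\mathfrak M(\mathcal P)\ge c_T\min\Big\{1,\ \frac1{\sqrt N}+\frac{s^{(T+1)/2}\log d}N\Big\}.$$

Both bounds also hold for $\theta_a-\theta_{a'}$ when $a_1\ne a_1'$.

For fixed $T$ and $d\ge N$, we have $L\asymp\log d$. In (b), the outcome and its post-baseline ancestors number at most $Ts^{T-1}$, so $s_*\le\sqrt T\,s^{(T+1)/2}$. Hence, in the common range of Theorems 1 and 3, **the BGL estimator truncated to $[0,1]$ is minimax up to constants in both classes.**

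**Remark 2 (The threshold for sparse dynamics).** In (b), root-$N$ estimation is possible exactly when
$$s=O\big\{(N/\log^2d)^{1/(T+1)}\big\}.$$
The regression $\mu_1$ can involve $s^T$ baseline variables. Even if it were linear, the usual ultra-sparsity condition on it would give the exponent $1/(2T)$. For two stages, the threshold is $N^{1/3}$ in place of $N^{1/4}$, up to logarithms.

### 3.3 Properties of the general estimator

The next result assumes no model. Put
$$M_0:=\mathbb P_n\mu_1-\theta,\qquad M_t:=\mathbb P_n[w_t(\mu_{t+1}-\mu_t)],\qquad R_t:=\mathbb P_n[(w_t-w_{t-1})(\mu_t-\hat\mu_t)].$$

**Theorem 4 (Stagewise error bounds).** Let Assumption 1 hold, and condition on the training half. Then
$$\hat\theta^{(1)}-\theta=\sum_{t=0}^TM_t+\sum_{t=1}^TR_t,\qquad E\Big(\sum_{t=0}^TM_t\Big)^2\le \frac{c_0^{-2T}}n.$$
For every $t$ and every perturbation $\lambda$, both of the following hold:
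$$E|R_t|\le Cc_0^{-t}\Big\{\sqrt{\mathcal C(\lambda)/N}+\|\mu_t-Q_{t,\lambda}\|_{(t)}+N^{-3/2}\Big\},\tag{3.1}$$
$$E|R_t|\le Cc_0^{-t-1}\Big\{\big(\|\hat\pi_t-\pi_t\|_{(t)}+N^{-1/2}\big)\|\hat\mu_t-\mu_t\|_{(t)}+N^{-3}\Big\}.\tag{3.2}$$

The estimator thus keeps the usual product bound and gains a second bound that does not involve the propensity score. In particular, it is sequentially doubly robust. It is consistent if, at each stage, either $\hat\pi_t$ is consistent or $\mu_t$ is consistently approximated by a perturbation of cost $o_p(N)$.

## 4 Supporting results

### 4.1 A complexity inequality for composed kernels

**Theorem 5 (Complexities add in quadrature).** Fix any kernels $q_j$, any dictionary, and any outcome function with values in $[0,1]$. Fix histories $h_1,\dots,h_n$ at a stage $t$, and let $\xi_1,\dots,\xi_n$ be independent uniform signs. For all $v\in\mathbb R^n$ and $B>0$,
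$$E\sup_{\mathcal C(\lambda)\le B}\Big|\sum_{i=1}^nv_i\xi_i\,(Q_{t,\lambda}-Q_{t,0})(h_i)\Big|\le2\sqrt{3B}\,\|v\|_2 .$$

There is no Lipschitz condition, and the number of kernels enters only through $B$. The idea is that an atom of amplitude $b$ affects a trajectory so weakly that observing the trajectory is less informative than seeing the atom itself with probability $2b^2$. One such partial view dominates all $n$ trajectories simultaneously, and it carries only $O(B)$ units of information.

**Remark 3 (Related inequalities).** The comparison of a noisy channel with an erasure channel, and its tensorization, come from Samorodnitsky (2016) and Polyanskiy and Wu (2017, Section 6). We use a version with input-dependent erasures and channels that depend on earlier outputs. Bounding the complexity of a class by the information needed to encode signs goes back at least to Aaronson (2007); see also Xu and Raginsky (2017). Fathollah Pour and Ashtiani (2022) and He and Goldfeld (2024) use noise between layers to obtain other generalization bounds. For a product of unrelated classes, vector contraction (Maurer, 2016) gives the sum of their complexities. Theorem 5 gives their Euclidean norm, as the following results make explicit.

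### 4.2 The cost of the true model

**Proposition 1 (Sparse models).** Under the conditions of Theorem 1, the following holds with probability at least $1-1/N$ over the training half. The dictionary of Section 2.2 admits a perturbation $\lambda^*$ such that $Q_{t,\lambda^*}=\mu_t$ almost surely on $\{I_{t-1}=1\}$ for every $t$, and
$$\mathcal C(\lambda^*)\le \frac{Cs_*^2L^2}{\kappa^2N}.$$

The construction treats an $\ell_1$-bounded error as a mixture of coordinates, as in Maurey's method (Pisier, 1981).

The phenomenon is not specific to sparsity. For each $j$, let $\mathcal U_j$ be a class of $q_j$-centered functions that contains zero and is bounded by $\epsilon_j\in(0,1/12]$. Let $\mathcal N_j(\cdot)$ be its covering number in the supremum norm, with centers in the class. Suppose that
$$\Gamma_j:=\int_0^{\epsilon_j}\sqrt{L+\log\mathcal N_j(u)}\,du<\infty .$$

**Proposition 2 (General models).** There is one dictionary with the following property. For every $J$ and all $u_j\in\mathcal U_j$, $j\in J$, the kernels equal to $(1+u_j)q_j$ on $J$ and to $q_j$ elsewhere form a perturbation of cost at most $C\sum_{j\in J}\Gamma_j^2$.

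Consequently, suppose that the relative errors of the fitted kernels of the variables entering $Y$ and their ancestors lie in such classes. Theorem 4 then bounds the error of $\hat\theta^{(1)}$ by
$$Cc_0^{-T}N^{-1/2}\Big\{1+\Big(\sum_{j\in J}\Gamma_j^2\Big)^{1/2}\Big\}.$$

## 5 Polynomial-time computation in the root-$N$ regime

Condition (2.2) has infinitely many constraints. Polynomially many suffice whenever $s_*$ is below the root-$N$ threshold by a factor $N^\epsilon$.

Let $\boldsymbol\zeta$ be a nonempty set of labels from (2.4) with distinct indices $j$, all satisfying $t(j)\ge t$. Its degree is the sum of their degrees. Define
$$f_{\boldsymbol\zeta}(\bar s_t):=E_q\Big[Y\prod_{\zeta\in\boldsymbol\zeta}\bar u_\zeta\ \Big|\ \bar S_t=\bar s_t\Big],$$
where $E_q$ refers to the fitted model. For degrees up to $k_0$, compute Monte Carlo approximations $\tilde f_{\boldsymbol\zeta}$ at the observed histories. Use enough draws that all errors are at most $N^{-1}p^{-2k_0}$ with probability at least $1-1/N$. Replace (2.2) by
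$$\big|\mathbb P_n[(w-w_{t-1})\tilde f_{\boldsymbol\zeta}]\big|\le c_0^{-t}\sqrt{3k_0L/n}\;\|\tilde f_{\boldsymbol\zeta}\|_n,\qquad\deg\boldsymbol\zeta\le k_0.\tag{5.1}$$

**Theorem 6 (A tractable estimator).** Fix $T,c_0,\kappa$ and $\epsilon\in(0,1/2)$, and put $k_0=\lceil1/\epsilon\rceil$. Let Assumptions 1 and 2 hold with $s_*\sqrt L\le N^{1/2-\epsilon}$. Then the modified estimator has error $O(N^{-1/2}+s_*L/N)$ in expectation, and Theorem 2 holds for it.

Beyond the Lasso fits, this estimator needs $(pN)^{O(1/\epsilon)}$ simulated trajectories. It also solves $2T$ convex quadratic programs, each with $n$ bounded variables and $p^{O(1/\epsilon)}$ linear constraints.

## 6 Discussion

Modeling every time-varying confounder is statistically much cheaper than a count of parameters suggests. After balancing, the price is the Euclidean norm of the sparsities of the equations that lead to the outcome, and no estimator pays less in the worst case. This holds without a model for treatment assignment and without a tractable form for any nested regression.

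The results have limits. The constant in (1.3) is exponential in $T$, and we claim optimality only for fixed $T$. The modeled covariates are bounded, and each single equation has sparsity $O(\sqrt{N/L})$, a range that contains the whole root-$N$ regime. The lower bounds assume that the number of candidate predictors is at least the cube of the number of active baseline predictors. Finally, we do not know whether the minimax rate can be attained in polynomial time when the parameters outnumber the trajectories.

---

# Supplementary Materials

## A The complexity inequality

### A.1 An auxiliary lemma

**Lemma S.1.** Let $q$ be a probability measure. Let $u_z$ be finitely many $q$-centered functions with $|u_z|\le b_z\le1/2$, and add a symbol $0$ with $u_0=0$ and $b_0=0$. Let $(\xi,Z)$ have any joint law with finite range. Given $(\xi,Z)$, draw $X$ from $(1+u_Z)q$, and let $V=Z$ with probability $2b_Z^2$ and $V=0$ otherwise. Then $\mathsf I(\xi;X)\le\mathsf I(\xi;V)$.

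### A.2 Proof of Theorem 5

Renumber the variables generated after stage $t$ as $X_1,\dots,X_m$. Deleting atoms of total weight $\delta$ changes $Q_{t,\lambda}$ by at most $\delta$ and does not increase the cost. We may therefore restrict the supremum to finitely supported $\lambda$. It suffices to show that, for every map $\xi\mapsto\lambda(\xi)$ into such perturbations of cost at most $B$,
$$E\sum_iv_i\xi_iQ_{t,\lambda(\xi)}(h_i)\le\sqrt{3B}\,\|v\|_2 .\tag{A.1}$$
Indeed, the terms involving $Q_{t,0}$ have mean zero. The two one-sided suprema are nonnegative, because $\lambda=0$ is allowed, and they have the same mean.

*Step 1: a coupling.* Given $\xi$, draw $Z_1,\dots,Z_m$ independently. Here $Z_j$ equals an atom $z$ of index $j$ with probability $\lambda_z(\xi)$, and equals $0$ otherwise. Using independent coins, put $V_j=Z_j$ with probability $2b_{Z_j}^2$ and $V_j=0$ otherwise.

Fix $i$. Starting from $h_i$, and independently of those coins, draw $X_1,\dots,X_m$ successively from $(1+u_{Z_j})q_j$. Given $\xi$, the variable $Z_j$ is independent of $X_{<j}$. So the trajectory follows the kernels $q_j^{\lambda(\xi)}$, and its outcome $Y_i$ satisfies $E[Y_i\mid\xi]=Q_{t,\lambda(\xi)}(h_i)$.

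Let $P_\pm$ be the law of $X=(X_1,\dots,X_m)$ given $\xi_i=\pm1$. Each is at total variation distance $\mathrm{TV}(P_+,P_-)/2$ from their average. Pinsker's inequality therefore gives
$$|E[\xi_iY_i]|\le\tfrac12\mathrm{TV}(P_+,P_-)\le\sqrt{\mathsf I(\xi_i;X)/2}.\tag{A.2}$$

*Step 2: replacing the trajectory by $V$.* Condition on $(X_{<j},V_{>j})$. Given in addition $(\xi_i,Z_j)$, the variable $X_j$ has law $(1+u_{Z_j})q_j$ at a fixed history, and $V_j$ is obtained from $Z_j$ by an independent coin. Lemma S.1 applies to this conditional law and gives
$$\mathsf I(\xi_i;X_j\mid X_{<j},V_{>j})\le\mathsf I(\xi_i;V_j\mid X_{<j},V_{>j}).$$
Adding $\mathsf I(\xi_i;X_{<j},V_{>j})$ to both sides yields
$$\mathsf I(\xi_i;X_{\le j},V_{>j})\le\mathsf I(\xi_i;X_{<j},V_{\ge j}).$$
Apply this for $j=m,m-1,\dots,1$ to get $\mathsf I(\xi_i;X)\le\mathsf I(\xi_i;V)$. The vector $V$ is the same for every $i$, and the signs are independent. Hence the quantities $\mathsf I(\xi_i;X)$ in (A.2) sum to at most
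$$\sum_i\mathsf I(\xi_i;V)\le\mathsf I(\xi;V).\tag{A.3}$$

*Step 3: the information in $V$.* Put $\delta:=\min(2B,1/2)$. Let $\rho_j$ give mass $\delta e^{-\ell_z}$ to each atom $z$ of index $j$, and the remaining mass $1-\delta_j$ to $0$. By (2.1), $\sum_j\delta_j\le\delta$.

Given $\xi$, the $V_j$ are independent with $P_j(z):=P(V_j=z\mid\xi)=2b_z^2\lambda_z(\xi)$. Since $\ell_z\ge1$ and $b_z\le 1/2$, we have $P_j(z)\le\delta$. Therefore
$$\sum_j\mathrm{KL}(P_j\,\|\,\rho_j)\le\sum_z2b_z^2\lambda_z(\xi)\ell_z-\sum_j\log(1-\delta_j)\le2B+2\delta\le6B .$$
Mutual information is at most the mean divergence from any fixed reference law, so $\mathsf I(\xi;V)\le6B$. Combining this with (A.2), (A.3) and the Cauchy–Schwarz inequality proves (A.1). ∎

### A.3 Proof of Lemma S.1

Let $\varphi(x)=x\log x$ and $\eta_z=2b_z^2$. For a subprobability vector $\omega$ on the nonzero symbols, define
$$F(\omega):=\int\varphi\Big(1+\sum_z\omega_zu_z\Big)dq,\qquad G(\omega):=\sum_z\varphi(\eta_z\omega_z)+\varphi\Big(1-\sum_z\eta_z\omega_z\Big).$$
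If $\omega^\xi_z:=P(Z=z\mid\xi)$, then
$$\mathsf I(\xi;X)=EF(\omega^\xi)-F(E\omega^\xi),\qquad \mathsf I(\xi;V)=EG(\omega^\xi)-G(E\omega^\xi).$$
At an interior point, the second derivative of $F$ in a direction $e$ is
$$\int\frac{(\sum_ze_zu_z)^2}{1+\sum_z\omega_zu_z}\,dq\le2\Big(\sum_z|e_z|b_z\Big)^2\le\sum_z\frac{\eta_ze_z^2}{\omega_z}.$$
The last step uses Cauchy–Schwarz and $\sum_z\omega_z\le1$. The right side is at most the second derivative of $G$ in the same direction. Thus $G-F$ is convex, by continuity on the closed simplex, and Jensen's inequality gives the claim. ∎

## B The cost of the true model

### B.1 Proof of Proposition 1

*Step 1: the Lasso errors.* This step is a standard argument. Put $r_j:=300s_j\tau/\kappa$. For a small enough constant $c$ in Theorem 1, we have $r_j\le1/40$, and hence $\tau\le\kappa/(32s_j)$. Also $r_j\ge1/N$, because $\kappa\le1$.

For $j\in J$, the coordinates of the gradient of the unpenalized loss at $\beta_j$ are averages of centered variables in $[-2,2]$. The entries of its Hessian $\hat\Sigma_j$ are averages of variables in $[-1,1]$. By Hoeffding's inequality, outside an event of probability at most $4p^3e^{-4.5L}\le1/N$, all gradient coordinates are at most $\tau/2$ in absolute value and all Hessian entries are within $\tau$ of their means. We work on the complement of that event.

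Suppose that $\|\Delta\|_1\le1/2$ and that the penalized loss at $\beta_j+\Delta$ is no larger than at $\beta_j$. Let $D(\Delta)\ge0$ be the remainder in the first-order expansion of the unpenalized loss, and let $K$ be the support of $\beta_j$. Then
$$D(\Delta)\le\tfrac32\tau\|\Delta_K\|_1-\tfrac12\tau\|\Delta_{K^c}\|_1,$$
which implies $\|\Delta\|_1\le4\sqrt{s_j}\|\Delta\|_2$.

Because the responses lie in $[-1,1]$, we have $|\phi_j'''|\le2\phi_j''$. So $\phi_j''$ changes by a factor of at most $e$ over a distance of $1/2$. Consequently
$$D(\Delta)\ge\frac{\Delta^\top\hat\Sigma_j\Delta}{2e}\ge\frac1{2e}\Big(\frac\kappa{16s_j}-\tau\Big)\|\Delta\|_1^2\ge\frac{\kappa\|\Delta\|_1^2}{64e\,s_j}.$$
The two bounds give $\|\Delta\|_1\le96e\,s_j\tau/\kappa\le r_j$. The sublevel set of the penalized loss is convex, so all of it lies within $\ell_1$ distance $r_j$ of $\beta_j$. Thus a minimizer exists, and $\Delta_j:=\beta_j-\hat\beta_j$ satisfies $\|\Delta_j\|_1\le r_j$.

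*Step 2: the perturbation.* Substitute $v=\Delta_j^\top U_j$ in (2.3). For $j\in J$, the true kernel is
$$\Big(1+\sum_{\zeta\text{ of index }j}c_\zeta\bar u_\zeta\Big)q_j,\qquad c_\zeta:=10^k\Delta_{jl_1}\cdots\Delta_{jl_k}.\tag{B.1}$$
The coefficients of degree $k$ have total absolute value at most $(10r_j)^k$.

Choose $i\in\{1,\dots,N\}$ with $20r_j\le2^{-i}<40r_j$. Give the atom $\operatorname{sign}(c_\zeta)2^{-i}\bar u_\zeta$ the weight $2^i|c_\zeta|$. These weights sum to at most one and reproduce (B.1). Their cost is at most
$$2^{-i}\sum_{k\ge1}4kL(10r_j)^k\le CLr_j^2 .$$
Give zero weight to all other atoms, and call the result $\lambda^*$. Summing over $j\in J$ gives the stated bound on $\mathcal C(\lambda^*)$.

*Step 3: identification.* The kernels $q_j^{\lambda^*}$ are correct on $J$. By Assumption 2, these kernels and $y$ depend only on $(S_1,X_J)$. Integrate the variables out in reverse order. At each step the integrand depends only on $(S_1,X_J)$, so the kernels outside $J$ have no effect. This is the recursion (1.1), and so $Q_{t,\lambda^*}=\mu_t$ almost surely on $\{I_t=1\}$. By overlap, the same holds on $\{I_{t-1}=1\}$. ∎

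### B.2 Proof of Proposition 2

Fix $j$. For $u\in\mathcal U_j$, let $u^{(0)}=0$, and for $k\ge1$ let $u^{(k)}$ be a nearest point in a minimal $2^{-k}\epsilon_j$-net. Then $u=\sum_{k\ge1}(u^{(k)}-u^{(k-1)})$. The $k$th increment is bounded by $e_k:=3\cdot2^{-k}\epsilon_j$ and takes at most $\mathcal N_j(2^{-k}\epsilon_j)^2$ values. Put
$$\ell_k:=L+k+2\log\mathcal N_j(2^{-k}\epsilon_j),\qquad\Gamma:=\sum_ke_k\sqrt{\ell_k},\qquad\omega_k:=2e_k+\frac{e_k\sqrt{\ell_k}}{2\Gamma}.$$
Comparing the sum with the integral gives $\Gamma\le C\Gamma_j$. Also $\sum_k\omega_k=6\epsilon_j+1/2\le1$.

Take as atoms the possible $k$th increments divided by $\omega_k$, with amplitude $e_k/\omega_k\le1/2$ and code length $\ell_k$. Over all $j$, we have $\sum_ze^{-\ell_z}\le me^{-L}\le1$. The function $u$ is represented by giving its $k$th atom the weight $\omega_k$. The cost of this representation is $\sum_ke_k^2\ell_k/\omega_k\le2\Gamma^2$. Sum over $j\in J$. ∎

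## C Theory for the balanced estimators

Let $\mathcal F_t$ be generated by the training half and by $(\bar S_{ti},\bar A_{t-1,i})_{i\le n}$. Let $\mathcal G_t$ add $(A_{ti})_{i\le n}$. By induction, $w_t$ is $\mathcal G_t$-measurable and $0\le w_t\le c_0^{-t}I_t$. Define the oracle update
$$w_t^\circ:=w_{t-1}\mathbf 1\{A_t=a_t\}/\pi_t .$$

### C.1 Auxiliary lemmas

**Lemma S.2.** For every $\lambda$, $\ \|Q_{t,\lambda}-\hat\mu_t\|_\infty^2\le\min\{1,\ \mathcal C(\lambda)/(2\log N)\}$.

**Lemma S.3.** $P(w_t^\circ\in\mathcal W_t\mid\mathcal F_t)\ge1-N^{-3}$.

### C.2 Proof of Theorem 4

Summation by parts gives
$$\hat\psi=w_TY+\sum_{t=1}^T(w_{t-1}-w_t)\hat\mu_t .$$
Subtracting the same identity with $\mu_t$ in place of $\hat\mu_t$ gives the decomposition.

Given $\mathcal G_t$, the summands of $M_t$ are independent, and they are centered by (1.1). The $M_t$ are therefore orthogonal, and $EM_t^2\le c_0^{-2t}/(4n)$. Summing over $t$ proves the variance bound.

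We always have $|R_t|\le c_0^{-t}$, so the exceptional event in Lemma S.3 contributes at most $c_0^{-t}N^{-3}$ to $E|R_t|$. Off this event, $w_t$ satisfies (2.2). Writing $\mu_t-\hat\mu_t=(Q_{t,\lambda}-\hat\mu_t)+(\mu_t-Q_{t,\lambda})$ proves (3.1).

Off the same event, projection onto $\mathcal W_t$ cannot increase the distance to $w_t^\circ$. Hence
$$\|w_t-w_t^\circ\|_n\le\|\tilde w_t-w_t^\circ\|_n\le c_0^{-t-1}\|I_{t-1}(\hat\pi_t-\pi_t)\|_n .\tag{C.1}$$
Now split $w_t-w_{t-1}=(w_t-w_t^\circ)+(w_t^\circ-w_{t-1})$ in $R_t$. The first part is bounded by (C.1) and Cauchy–Schwarz. Given $\mathcal F_t$, the second part is an average of independent centered terms, and its second moment is at most $c_0^{-2t}\|\hat\mu_t-\mu_t\|_{(t)}^2/n$. This proves (3.2). ∎

### C.3 Proof of Theorem 1

On the event of Proposition 1, apply (3.1) with $\lambda=\lambda^*$ and sum over $t$. On the complement, which has probability at most $1/N$, use $|\hat\theta^{(1)}-\theta|\le Cc_0^{-T}$. The same bound holds for $\hat\theta^{(2)}$, and hence for the average. ∎

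### C.4 Proof of Theorem 2

The condition $s_*L=o(\sqrt N)$ implies the sparsity condition of Theorem 1 for large $N$. By Proposition 1, $\mathcal C(\lambda^*)=o(1)$ with probability tending to one. Inequality (3.1) and Lemma S.2 then give
$$R_t=o_p(N^{-1/2}),\qquad\|I_{t-1}(\hat\mu_t-\mu_t)\|_n=o_p(1).\tag{C.2}$$

(a) Apply Hoeffding's inequality to $M_0$, and to each $M_t$ conditionally on $\mathcal G_t$. With probability at least $1-\alpha$,
$$|M_t|\le\|w_t\|_n\sqrt{\frac{\log\{2(T+1)/\alpha\}}{2n}}\qquad\text{for }t=0,\dots,T.$$
The stated half-width is $\sqrt2$ times the sum of these bounds. Since $\|w_0\|_n=1$, the excess is at least of order $n^{-1/2}$. It absorbs $\sum_tR_t$ by (C.2).

(b) We have $\|w_t^\circ-W_t\|_n\le c_0^{-1}\|w_{t-1}-W_{t-1}\|_n$, where $W_0=1$. Together with (C.1), induction gives $\|w_t-W_t\|_n=o_p(1)$. Given $\mathcal G_t$, the average $\mathbb P_n[(w_t-W_t)(\mu_{t+1}-\mu_t)]$ is centered, with variance at most $\|w_t-W_t\|_n^2/n$. Hence
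$$\hat\theta^{(1)}=\mathbb P_n\psi+o_p(N^{-1/2}).$$
Averaging the two halves gives the expansion.

Both $\psi$ and $\hat\psi$ are uniformly bounded, and $\|\hat\psi-\psi\|_n=o_p(1)$. Thus $\hat\sigma^2-\sigma^2=o_p(1)$. Lindeberg's central limit theorem completes the proof. ∎

### C.5 Proofs of the auxiliary lemmas

*Proof of Lemma S.2.* At any history,
$$\mathrm{KL}(q_j^\lambda\,\|\,q_j)\le\int\Big(\sum_{z\text{ of index }j}\lambda_zu_z\Big)^2dq_j\le\sum_{z\text{ of index }j}\lambda_zb_z^2 .$$
By the chain rule, the divergence between the two trajectory laws is at most $\mathcal C(\lambda)/\log N$. Apply Pinsker's inequality. ∎

*Proof of Lemma S.3.* Condition on $\mathcal F_t$. The $w_{ti}^\circ$ are independent, lie in $[0,c_0^{-t}]$, and have means $w_{t-1,i}$. They satisfy the box constraints in $\mathcal W_t$. Put
$$D_B:=\sup_{\mathcal C(\lambda)\le B}\big|\mathbb P_n[(w_t^\circ-w_{t-1})(Q_{t,\lambda}-\hat\mu_t)]\big| .$$
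Symmetrize with an independent copy of $w_t^\circ$, and apply Theorem 5 with $v$ equal to the difference of the two copies. This gives
$$ED_B\le2\sqrt3\,c_0^{-t}\sqrt{B/n}.$$
By Lemma S.2 and the bounded differences inequality,
$$P\big(D_B>5c_0^{-t}\sqrt{B/n}\big)\le\exp\{-4.5\max(B,2\log N)\}\le N^{-4.5}e^{-2B}.$$
Sum this over $B_k=4^k/N^2$, $k\ge0$. The total is at most $N^{-4.5}(\log_2N+2)\le N^{-3}$.

For any $\lambda$ of finite cost, the smallest $B_k\ge\mathcal C(\lambda)$ satisfies $\sqrt{B_k}\le2\{\sqrt{\mathcal C(\lambda)}+1/N\}$. Hence (2.2) holds for $w_t^\circ$ outside the exceptional event. ∎

## D The lower bounds

The proof compares two mixtures in which weak confounding is hidden among many coordinates, in the spirit of Robins and Ritov (1997) and Cai and Guo (2017).

### D.1 Auxiliary lemmas

**Lemma S.4.** Let $V_1,\dots,V_s$ be independent signs with mean $v\ge0$. Let $\gamma>0$ satisfy $\gamma^2s\le1$ and $\gamma sv\le1$. Then
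$$c\gamma sv\le E\tanh\Big(\gamma\sum_lV_l\Big)\le\gamma sv.$$

**Lemma S.5.** Let $\alpha_j\ge0$ with $\sum_j\alpha_j^2=1$. Let the $X_j$ be independent signs with means in $[c_1\delta\alpha_j,\delta\alpha_j]$, where $0<\delta\le1/4$ and $c_1>0$. Then $E\sin(\sum_j\alpha_jX_j)\ge c\,c_1\delta$.

**Lemma S.6.** Let $S$ have independent sign coordinates with means in $[-1/2,1/2]$, and let $\eta$ be any random variable with $E\eta^2\le2$. Then $\lambda_{\min}(E[\cosh^{-2}(\eta)SS^\top])\ge c$.

### D.2 Proof of Theorem 3

In case (a), put $s_\circ:=s_*$ and $\alpha_j:=s_j/s_*$, and take
$$Y:=\tfrac12+\tfrac12\sin\Big(\sum_{j\le m_0}\alpha_jX_j\Big).$$
In case (b), put $s_\circ:=s^{(T+1)/2}$, $m_0:=s^{T-1}$ and $s_j:=s$. In both cases, let
$$K:=\sum_{j\le m_0}s_j\le d^{1/3},\qquad\varepsilon^2:=\min\Big\{\frac{\log d}{24N},\ \frac1{4s_\circ}\Big\}.$$
Then $\varepsilon\le1/2$ and $\varepsilon s_j\le1$.

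*Step 1: the laws.* Choose $K$ disjoint blocks of $\lfloor d/K\rfloor$ baseline coordinates, and assign $s_j$ blocks to each $j\le m_0$. A selection $\varsigma$ picks one coordinate from each block. For $\omega\in\{-1,1\}$, define $P_{\omega,\varsigma}$ as follows, using an unobserved sign $Z$.

- The event $A_1=a_1$ has probability $1/2$. On this event, $Z$ is uniform. Off it, $Z=\omega$ with probability $3/4$.
- Given $(A_1,Z)$, the coordinates of $S_1$ are independent. The selected ones have mean $\varepsilon Z$, and the others have mean zero.
- On $A_1=a_1$, the variable $X_j$, $j\le m_0$, has coefficient $\varepsilon$ on each of its $s_j$ selected coordinates.
- In case (b), on $A_1=a_1$, these $m_0$ variables are the leaves of a complete $s$-ary tree with one level per visit and root $S_{T+1,1}$. Each internal vertex has coefficient $s^{-1/2}$ on each of its $s$ children.
- All other post-baseline coordinates are independent uniform signs. This includes every such coordinate when $A_1\ne a_1$. Later treatments are independent fair coins and have no effect.

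Generate the potential covariates from $S_1$ with independent noise, so that ignorability and consistency hold. Since $A_1\perp S_1\mid Z$ and $P(A_1=a_1\mid Z)\in\{2/5,2/3\}$, overlap holds with $c_0=1/3$.

Given $Z$, under the path $a$, the coordinates within each visit are independent. By Lemma S.4, $X_j$ has mean $Z\bar m_j$ for $j\le m_0$, where
$$c\varepsilon^2s_j\le\bar m_j\le\varepsilon^2s_j.$$
In case (b), repeated use of Lemma S.4 shows that the tree vertices in $S_{t+1}$ have mean $Zv_t$, where
$$c^t\varepsilon^2s^{(t+1)/2}\le v_t\le\varepsilon^2s^{(t+1)/2}\le1/4 .\tag{D.1}$$
Every linear predictor therefore has second moment at most $2$ given $Z$. Apply Lemma S.6 conditionally on $Z$, and use $P(I_t=1)=2^{-t}$. This verifies Assumption 2(c) with $\kappa_T=c2^{-T}$. Hence $P_{\omega,\varsigma}\in\mathcal P$.

*Step 2: separation.* Let $G(z):=E[Y(a)\mid Z=z]$, which depends on neither $\varsigma$ nor $\omega$. Since $P(Z=\omega)=5/8$, the values of $\theta$ for $\omega=1$ and $\omega=-1$ differ by $\{G(1)-G(-1)\}/4$. Use Lemma S.5 with $\delta=\varepsilon^2s_*$ in case (a), and (D.1) in case (b). Together with symmetry under a global change of sign, they give
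$$G(1)-G(-1)\ge c_T\,\varepsilon^2s_\circ .\tag{D.2}$$

*Step 3: a reference law.* Define $R_\omega$ by two changes to the construction. The vector $S_1$ is uniform and independent of everything else. On $A_1=a_1$, the variables $X_j$, $j\le m_0$, are independent given $Z$, with means $Z\bar m_j$.

The observed-data law under $R_\omega$ does not depend on $\omega$. Indeed, $Z$ is uniform when $A_1=a_1$, and it affects no observed variable otherwise.

We compare $P_{\omega,\varsigma}$ with $R_\omega$ when $Z$ is included in the data. On $A_1=a_1$, the likelihood ratio for one unit is $\prod_j\Lambda_{j,\varsigma}$, where
$$\Lambda_{j,\varsigma}:=\prod_{l\in\varsigma_j}(1+\varepsilon ZS_{1l})\;\frac{1+X_j\tanh(\varepsilon\sum_{l\in\varsigma_j}S_{1l})}{1+X_jZ\bar m_j}$$
and $\varsigma_j$ is the set of coordinates selected for $j$. When $A_1\neq a_1$, the fraction is absent. Under $R_\omega$ and given $(A_1,Z)$, the variables involved in different $j$ are independent.

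*Step 4: the second moment.* Take two selections $\varsigma,\varsigma'$. Let $O=\varsigma_j\cap\varsigma_j'$ have $k$ elements, and condition on $Z$ and $A_1=a_1$. Let $g(S_O)$ be the conditional mean of $X_j$ under $P_{\omega,\varsigma}$, given the baseline coordinates in $O$. It is the same function for $\varsigma'$.

The remaining coordinates of $\varsigma_j$ and $\varsigma_j'$ are disjoint. Integrating them out, and then integrating $X_j$, gives
$$E_{R_\omega}[\Lambda_{j,\varsigma}\Lambda_{j,\varsigma'}\mid Z,A_1=a_1]=(1+\varepsilon^2)^k\Big\{1+\frac{E'(g-Z\bar m_j)^2}{1-\bar m_j^2}\Big\}.\tag{D.3}$$
Under $E'$, the coordinates in $O$ are independent with mean $2\varepsilon Z/(1+\varepsilon^2)$.

Flipping one coordinate changes $g$ by at most $2\varepsilon$, so $\operatorname{Var}'(g)\le k\varepsilon^2$. The mean of $g$ is $Z\bar m_j$ when the coordinates have mean $\varepsilon Z$, and passing to $E'$ changes each coordinate mean by at most $\varepsilon$. Hence $|E'g-Z\bar m_j|\le k\varepsilon^2\le1$. Finally, $1-\bar m_j^2\ge1-\tanh^2(1)>2/5$.

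It follows that (D.3) is at most $(1+\varepsilon^2)^k(1+5k\varepsilon^2)\le e^{6k\varepsilon^2}$. When $A_1\ne a_1$, the corresponding expectation is $(1+\varepsilon^2)^k$, which obeys the same bound.

Now draw $\varsigma$ and $\varsigma'$ independently and uniformly. Their total overlap is binomial with parameters $K$ and $1/\lfloor d/K\rfloor$. Let $\bar P_\omega$ be the mixture of $P_{\omega,\varsigma}^{\otimes N}$ over $\varsigma$. Then
$$1+\chi^2(\bar P_\omega\,\|\,R_\omega^{\otimes N})\le\Big(1+\frac{e^{6N\varepsilon^2}}{\lfloor d/K\rfloor}\Big)^K\le\exp(2K^2d^{-3/4})\le\exp(2d^{-1/12}).$$
For $d\ge d_0$, the observed-data marginals of $\bar P_1$ and $\bar P_{-1}$ are therefore within total variation $1/2$. The target is constant on the support of each mixture. Le Cam's two-point inequality and (D.2) give
$$\mathfrak M(\mathcal P)\ge c_T\,\varepsilon^2s_\circ\ge c_T'\min\{1,\ s_\circ\log d/N\}.$$

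*Step 5: the parametric term.* Let all treatments be independent fair coins. Let the baseline coordinates be independent, with $ES_{11}=\pm1/(4\sqrt N)$ and the other means zero. On $A_1=a_1$, use the following coefficients.

- In case (a), give $X_j$ the coefficient $\alpha_j/4$ on $S_{11}$.
- In case (b), join $S_{11},S_{21},\dots,S_{T+1,1}$ in a chain with unit coefficients.

All other post-baseline coordinates are independent uniform signs. Both laws belong to $\mathcal P$, by Lemma S.6.

The two values of $\mu_1$ at $S_{11}=\pm1$ differ by at least $c$ in case (a), by Lemma S.5, and by $\tanh^T(1)$ in case (b). The targets thus differ by at least $c_T/\sqrt N$. The Kullback–Leibler divergence between the $N$-sample laws is below $1/2$, so Le Cam's inequality gives $\mathfrak M(\mathcal P)\ge c_T/\sqrt N$. Combining the two lower bounds proves (a) and (b).

In each construction, a path with $a_1'\neq a_1$ also satisfies Assumption 2, and $\theta_{a'}$ is the same under all the laws being compared. This proves the statement about the DTE. ∎

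### D.3 Proofs of the auxiliary lemmas

*Proof of Lemma S.4.* The expectation vanishes at $v=0$. Its derivative with respect to the common mean is
$$\frac s2\,E[\tanh(W+\gamma)-\tanh(W-\gamma)],\qquad W:=\gamma\sum_{l<s}V_l .$$
This is at most $\gamma s$. For means in $[0,v]$ we have $EW^2\le2$, so $P(|W|\le2)\ge1/2$. Since $\gamma\le1$, the derivative is at least $\gamma s/\{2\cosh^2(3)\}$. Integrate from $0$ to $v$. ∎

*Proof of Lemma S.5.* Write $m_j=EX_j$. The expectation is the imaginary part of $\prod_j(\cos\alpha_j+\mathrm im_j\sin\alpha_j)$. Its modulus is at least $\prod_j\cos\alpha_j\ge e^{-1}$. Its argument is $\sum_j\arctan(m_j\tan\alpha_j)$. On $[0,1]$ we have $x\le\tan x\le2x$ and $x/2\le\arctan x\le x$. So the argument lies in $[c_1\delta/2,\,2\delta]\subseteq[0,1/2]$, and the claim follows. ∎

*Proof of Lemma S.6.* For a unit vector $v$, put $V=v^\top S$. Then $\operatorname{Var}(V)\ge3/4$ and $E(V-EV)^4\le C$, so $EV^4\le C(EV^2)^2$. The Paley–Zygmund inequality gives $P(V^2\ge3/8)\ge c$. For a large absolute constant $C'$, Chebyshev's inequality gives $P(|\eta|>C')\le c/2$. Restrict the expectation to the event $\{V^2\ge3/8,\ |\eta|\le C'\}$. ∎

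## E Proof of Theorem 6

Include the simulation draws in the training information, so that $w_t$ remains $\mathcal G_t$-measurable. There are at most $2p^{2k_0}$ labels $\boldsymbol\zeta$ of degree at most $k_0$. Each simulated integrand is bounded by one, so Hoeffding's inequality gives the stated number of draws.

*Feasibility.* Given $\mathcal F_t$, Hoeffding's inequality also shows that $w_t^\circ$ violates (5.1) with probability at most $4p^{2k_0}e^{-6k_0L}\le N^{-3}$. This replaces Lemma S.3.

*An expansion.* Work on the event of Proposition 1, and put $r:=(\sum_{j\in J}r_j^2)^{1/2}$. Then $r=O(s_*\sqrt{L/N})=O(N^{-\epsilon})$, so $r\le1/20$ for large $N$. If $J$ is empty, then $R_t=0$, so assume $r>0$. Multiplying the likelihood ratios (B.1) gives the absolutely convergent series
$$Q_{t,\lambda^*}-\hat\mu_t=\sum_{\boldsymbol\zeta}c_{\boldsymbol\zeta}f_{\boldsymbol\zeta},\qquad c_{\boldsymbol\zeta}:=\prod_{\zeta\in\boldsymbol\zeta}c_\zeta ,$$
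where $c_\zeta=0$ for indices outside $J$. We claim that
$$\sum_{\boldsymbol\zeta}x^{\deg\boldsymbol\zeta}\,|c_{\boldsymbol\zeta}|\,\|f_{\boldsymbol\zeta}\|_n\le40xr\qquad\text{for }1\le x\le\frac1{20r}.\tag{E.1}$$

To prove this, fix one label $\zeta_j$ for each $j\in J$ with $t(j)\ge t$. For real numbers $\gamma_F$ indexed by subsets $F$ of these indices,
$$E_q\Big[\Big(\sum_F\gamma_F\prod_{j\in F}\bar u_{\zeta_j}\Big)^2\ \Big|\ \bar S_t\Big]\le\sum_F\gamma_F^2 .$$
This follows by induction on the last index $j$. Write the sum as $D+\bar u_{\zeta_j}D'$, with $D$ and $D'$ determined by the past. The cross term has mean zero, and $|\bar u_{\zeta_j}|\le1$. By duality and $|Y|\le1$, it follows that $\sum_Ff_{\zeta_F}^2\le1$ at every history, where $\zeta_F=\{\zeta_j:j\in F\}$. Hence $\sum_F\|f_{\zeta_F}\|_n^2\le1$.

Let $\rho_j:=\sum_{\zeta\text{ of index }j}x^{\deg\zeta}|c_\zeta|\le20xr_j$, and discard indices with $\rho_j=0$. Draw the $\zeta_j$ independently, with probabilities $x^{\deg\zeta}|c_\zeta|/\rho_j$. The left side of (E.1) equals
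$$E\sum_{F\ne\emptyset}\Big(\prod_{j\in F}\rho_j\Big)\|f_{\zeta_F}\|_n\le\Big\{\prod_j(1+\rho_j^2)-1\Big\}^{1/2}\le\big\{e^{(20xr)^2}-1\big\}^{1/2}\le40xr .$$
This proves the claim.

*The remainder.* Apply (5.1) to the terms of degree at most $k_0$, and use (E.1) with $x=1$. Their contribution to $R_t$ is $O(r\sqrt{L/N})$. The simulation errors add $O(1/N)$, because $|c_{\boldsymbol\zeta}|\le1$. By (E.1) with $x=1/(20r)$, the remaining terms have total empirical norm at most $2(20r)^{k_0+1}=O(1/N)$.

Thus, outside an event of probability $O(1/N)$,
$$|R_t|=O(s_*L/N).$$
The decomposition of Theorem 4, inequality (C.1) and Lemma S.2 are unchanged. The proofs in Sections C.3 and C.4 now apply, with this bound in place of (3.1). ∎
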